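\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fu}{\mathfrak u}\newcommand{\fm}{\mathfrak m}
\newcommand{\bi}{\mathbf i}\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
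\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\Fr}{Fr}

\title{The $\mathfrak{sl}_N$ volume conjecture for the figure-eight knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the volume conjecture for the figure-eight knot in every rank.
At $q=e^{\pi i/r}$, its $\mathfrak{sl}_N$ invariant with highest weight $(r-1)\rho$ grows exponentially in $r$, at the rate given by $(N^3-N)/6$ times the hyperbolic volume.
The polynomial factor is $r^{(N^2-1)/2}$.
\end{abstract}

\maketitle

\section{Introduction}

For a knot $K$ and integers $N,r\ge2$, let $\langle K\rangle_{N,r}$ be the reduced HOMFLY-PT polynomial of $K$ colored by the staircase diagram
\[
\bigl((N-1)(r-1),\ \dots,\ 2(r-1),\ r-1\bigr),
\]
evaluated at $a=q^N$ and then at $q=e^{\pi i/r}$.
For $N=2$ this is the Kashaev invariant, the subject of the volume conjecture \cite{Kas,MM}.
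Dimofte and Gukov \cite{DG} proposed an extension of the conjecture to higher rank, in which the growth is governed by a flat connection for the complexified group.
The $SL_N(\C)$ connection induced by a hyperbolic structure has $(N^3-N)/6$ times the hyperbolic volume \cite{GTZ}.
For our invariant and a hyperbolic knot, the proposal therefore takes the form
\begin{equation}\label{eq:VC}
\lim_{r\to\infty}\frac{2\pi}{r}\log|\langle K\rangle_{N,r}|=\frac{N^3-N}{6}\,\Vol(S^3\setminus K).
\end{equation}

For the figure-eight knot $4_1$, the case $N=2$ is classical, and the precise asymptotics is given in \cite{AH}.
In higher rank, Chen, Liu and Zhu \cite{CLZ}, extending work of Kawagoe, treated diagrams with one row, for which the limit does not depend on $N$.
They use the single sum formula proved in \cite{Kaw}.
Closed formulas are now known for all rectangles \cite{FZ}, but the staircase is not a rectangle if $N\ge3$.
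We know of no hyperbolic knot for which \eqref{eq:VC} has been established in all ranks.
In this article we establish it for $4_1$.
More precisely, we show for every $N\geq2$ that
\[
|\langle 4_1\rangle_{N,r}|\asymp r^{(N^2-1)/2}\exp\Bigl(\frac r{2\pi}\,\frac{N^3-N}{6}\,\Vol(S^3\setminus4_1)\Bigr)\qquad(r\to\infty),
\]
where $\asymp$ means that the ratio stays between two positive constants.

Our starting point is the method of Kawagoe \cite{Kaw}, who follows Habiro and Masbaum \cite{Ha,Mas} in replacing a full twist by an encircling element $\omega$.
At a root of unity, a single element does this for all colors.
We put $\omega$ and its inverse on two curves in the fiber of $4_1$ and obtain the invariant as the trace of their product $\Phi$.
This is Lyubashenko's action of the monodromy \cite{Ly}, in the form studied by Faitg \cite{Fa}.

The operator $\Phi$ lives over the trivial local system, where cluster coordinates degenerate.
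We move it along a family of unipotent local systems on which the monodromy acts by scaling.
This multiplies the eigenvalues by bounded positive factors, and it turns $\Phi$ into a product of cyclic quantum dilogarithms \cite{FK}.
For $N=2$, traces of such products were studied by Bonahon, Wong and Yang \cite{BWY}.
To return to the knot invariant, we show that in almost every weight all large eigenvalues are multiplied by the same factor.

Section 2 collects the results that we quote.
Section 3 defines $\omega$ and proves the trace formula.
Section 4 deforms and factorizes $\Phi$, and Section 5 studies its eigenvalues.
Section 6 derives the growth rate.

The proof uses the regularity of the two ideal tetrahedra of $S^3\setminus4_1$, so it does not apply directly to other knots.
We do not determine the constant factor in the asymptotics.

\section{Preliminaries}

We fix $N$ and let $r$ be large. Implied constants are independent of $r$. We put
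\[
n=\frac{N^2-N}2,\quad D=\frac{N^3-N}6,\quad q^x=e^{\pi ix/r},\quad \zeta^x=q^{2x},\quad \Theta=e^{rDv_3/\pi}.
\]
Here $v_3=\frac12\Vol(S^3\setminus 4_1)$ is the volume of the regular ideal tetrahedron.
Let $P\supset Q$ be the weight and root lattices of $\mathfrak{sl}_N$, with fundamental weights $\varpi_i$, simple roots $\alpha_i$, $(\alpha_i,\alpha_i)=2$ and $\rho=\sum\varpi_i$. We set $\varpi_0=0$.

\subsection{The quantum group}
Let $\cC$ be the ribbon category of finite-dimensional $P$-graded modules over Lusztig's quantum group of $\mathfrak{sl}_N$ at $q$.
Our convention for the braiding is that $c(x\otimes y)=q^{(\wt x,\wt y)}y\otimes x$ if $x$ is a highest weight vector.
Let $W_\lambda$ be the Weyl module with highest weight vector $v_\lambda$.
Then $\langle K\rangle_{N,r}$ is the scalar by which the $0$-framed long knot acts on the Steinberg module $St=W_{(r-1)\rho}$.

\begin{lemma}[\cite{Ne}, see also \cite{AG}]\label{lem:negron}
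The M\"uger center of $\cC$ is the image of a symmetric tensor embedding $\Fr\colon\operatorname{Rep}PGL_N\to\cC$.
The de-equivariantization $\bar\cC$ of $\cC$ along $\Fr$ is a finite modular tensor category of Frobenius--Perron dimension $Nr^{N^2-1}$.
The quantum function algebra is finitely generated and projective over $\C[PGL_N]$.
\end{lemma}

The functor $\Fr$ multiplies weights by $r$, and its tensor structure consists of roots of unity that depend only on weights.
The braiding with $\Fr(V)$ is the flip times the sign $q^{(\wt,\wt)}$.

Let $\cO=\int^{V}V^*\otimes V$ be the coend of $\cC$, and let $\fm\subset\C[PGL_N]\subset\cO$ be the ideal of the identity. We put
\[
\cL=\cO/\fm\cO.
\]
Natural transformations on $\bar\cC$ are those on $\cC$ that commute with tensoring by the objects $\Fr(V)$.
Hence the image of $\cL$ in $\bar\cC$ is the coend of $\bar\cC$.
So $\cL$ is a Hopf algebra in $\cC$ of dimension $Nr^{N^2-1}$, and its Hopf pairing $h$ is nondegenerate.
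The twist and its inverse define morphisms $\theta^{\pm}\colon\cL\to\C$.
By \cite{Ly}, $\cL$ has a two-sided integral $\Omega$, a component colored by $\Omega$ admits handle slides, and $p_\pm=\theta^{\pm}(\Omega)\ne0$.
The element $\Omega$ is invariant, since $\cC$ has no nontrivial invertible object.

The Drinfeld map sends $\xi\otimes v\in V^*\otimes V$ to the corresponding matrix entry of the double braiding with $V$.
It is an algebra map, and it is injective on $\cL$ because $h$ is nondegenerate.
By the formula for the $R$-matrix, the weights of $\cL$ are $O(r)$.
The same formula shows that $v_\lambda^*\otimes v_\lambda$ is sent to
\[
\ell_\lambda=K_{2\lambda},
\]
and that the other homogeneous elements $\xi\otimes v_\lambda$ are sent into $\fu^+_{>0}\ell_\lambda$.
Here $\fu^+$ is the algebra generated by the $E_i$, each multiplied by a suitable power of $K_i$, and $\fu^+_{>0}$ is its augmentation ideal.
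Taking $\lambda=\varpi_i$, we see that the image of $\cL$ contains $\fu^+$.

The algebra $\fu^+$ has dimension $r^n$, and its socle is spanned by one element $x_{\rm top}$.
The module $St$ is free over $\fu^+$ and remains simple in $\bar\cC$.
Therefore $\cL$ contains the free $\fu^+$-module $St^*\otimes St$, and
\begin{equation}\label{eq:top}
x_{\rm top}\text{ acts nontrivially on the object }\cL\in\cC .
\end{equation}

\subsection{The skein algebra of the fiber}
Let $\Sigma$ be a torus with one boundary circle and a marked point on that circle.
Let $a,b$ be the standard simple loops at the marked point.
The internal skein algebra $\cD$ \cite{BBJ,GuJS} is spanned by $\cC$-colored ribbon graphs in $\Sigma\times[0,1]$ whose legs end over the marked point, together with a \emph{state}, that is, a vector in the tensor product of the colors of the legs.
The relations are the local relations of $\cC$ and the rule that a coupon at the ends of the legs may be applied to the state.
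The product is stacking. The weight of the state gives a $Q$-grading.

A simple loop $\gamma$ at the marked point gives an algebra map $\cO\to\cD$, $f\mapsto f(\gamma)$.
The map $g\otimes f\mapsto g(b)f(a)$ is a bijection $\cO\otimes\cO\to\cD$.

The graphs colored by the M\"uger center span a subalgebra $\cZ$ (compare \cite{GaJS}).
It is the ring of functions on $\Hom(\pi_1\Sigma,PGL_N)$, with the usual action of mapping classes, and with the product twisted by roots of unity that depend on weights.
Homogeneous elements $x\in\cZ$ and $d\in\cD$ commute up to the sign $q^{(\wt x,\wt d)}$.
By Lemma \ref{lem:negron}, $\cD$ is finitely generated and projective over $\cZ$.
Its quotient by the ideal of the trivial representation is $\cD_0\cong\cL\otimes\cL$.

Let $\phi=t_at_b^{-1}$ be the product of opposite Dehn twists.
The open book with monodromy $\phi$ or $\phi^{-1}$ is $S^3$ with binding $4_1$.
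Its page is a plumbing of two Hopf bands of opposite signs, with cores $a$ and $b$.

\subsection{Quantum minors}
Two $N$-subsets $J,J'$ of $\{1,\dots,m\}$ are \emph{weakly separated} if there are no four indices that lie alternately in $J\setminus J'$ and $J'\setminus J$.
Let $\Delta^J$ denote the maximal minors of a quantum $N\times m$ matrix.

\begin{lemma}[\cite{LZ,Sc}]\label{lem:minors}
Weakly separated minors commute up to a power of $q$.
If $J'$ arises from $J$ by increasing one element, then $\Delta^{J'}\Delta^J=q\Delta^J\Delta^{J'}$.
For an $(N-2)$-subset $J$ and $i<j<k<l$ outside $J$,
\[
\Delta^{Jik}\Delta^{Jjl}=q\Delta^{Jij}\Delta^{Jkl}+q^{-1}\Delta^{Jil}\Delta^{Jjk}.
\]
If a weakly separated family contains $Jik$ and the four sets on the right, it remains weakly separated when $Jik$ is replaced by $Jjl$.
\end{lemma}

\section{A twisting element and a trace formula}

In this section, we express $\langle4_1\rangle_{N,r}$ as a trace on $\cL$.

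\begin{definition}
Let $\omega^{\pm}\in\cL$ be the invariant elements with $h(\omega^\pm,x)=\theta^{\pm}(x)$ for all $x\in\cL$. We put
\[
\Phi=\omega^+(a)\,\omega^-(b)\in\cD_0 .
\]
\end{definition}

Thus encircling strands of any colors by $\omega^\pm$ gives them a positive or negative full twist.
In particular $\omega^+\omega^-=1$.

Regard $\Sigma$ as part of the boundary of a solid torus with meridian $a$.
The internal skein module of the solid torus is $\cO$, and the action of $\cD$ on it descends to an action of $\cD_0$ on $\cL$.

\begin{lemma}\label{lem:omega}
This action identifies $\cD_0$ with $\End_\C(\cL)$.
We have $\det\Phi=1$ and $\Phi d\Phi^{-1}=\phi(d)$ for $d\in\cD_0$.
\end{lemma}

\begin{proof}
The element $g(b)$ acts by multiplication by $g$, and $f(a)$ acts by $(h(f,\cdot)\otimes1)\circ\Delta$.
Since $h$ is nondegenerate, this is the action of the Heisenberg double $\cL\otimes\cL^*$ on $\cL$.
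The resulting map to $\End_\C(\cL)$ is bijective, as convolution with the antipode gives an inverse.

The operator $\omega^+(a)$ inserts a full twist along the meridian disc.
It is therefore induced by a diffeomorphism of the solid torus, whose restriction to $\Sigma$ we take as $t_a$.
Hence conjugation by $\omega^+(a)$ is $t_a$.
Applying a mapping class that sends $a$ to $b$, we get the same statement for $b$.
Every automorphism of $\End_\C(\cL)$ is inner, so $\omega^+(a)$ and $\omega^+(b)$ are conjugate. This gives $\det\Phi=1$.
\end{proof}

\begin{proposition}\label{prop:trace}
We have $\langle4_1\rangle_{N,r}=\pm\tr(\Phi\,|\,\cL)$.
\end{proposition}

\begin{proof}
We define two morphisms $S,S'\colon\cD_0\otimes St\to St$.
For $S$, put a skein in a page of the open book, color the binding by $St$, cut it open at the marked point, and evaluate.
Centrally colored strands are transparent, so this factors through $\cD_0$.
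For $S'$, encircle a straight strand colored by $St$ by a ring colored by $\cL$, and put on the ring the coupon $\Phi$ and the action $\cD_0\otimes\cL\to\cL$.

In $S(xy\otimes w)$ we can carry the layer $y$ once around the binding.
In $S'(xy\otimes w)$ we can carry the coupon of $y$ once around the ring.
In both cases the legs of $y$ travel along a meridian, with framing tangent to it, so they describe the same framed braid $\beta$.
On the ring, $y$ becomes $\phi^{-1}(y)$ by Lemma \ref{lem:omega}. We glue the open book so that the same happens there.
Then both morphisms satisfy
\begin{equation}\label{eq:cyclic}
S(xy\otimes w)=\sum S(\phi^{-1}(y')x'\otimes w'),\qquad \sum y'\otimes x'\otimes w'=\beta(x\otimes y\otimes w).
\end{equation}

Let $e\in\End_\C(\cL)$ be the counit followed by the unit. It is an invariant idempotent of rank one.
The products $xy$ with $x\in\cD_0e$ and $y\in e\cD_0$ span $\cD_0$.
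So a solution of \eqref{eq:cyclic} is determined by its restriction to $\phi^{-1}(e)\cD_0e\otimes St\cong St$.
The solutions thus form a space of dimension at most one.

The operators $\Omega(a)\colon x\mapsto h(\Omega,x)1$ and $\Omega(b)\colon x\mapsto\Omega x$ factor through the unit object.
This allows us to cut the ring, and we find
\[
S'(\Omega(a))=h(\Omega,\omega^-)=p_-,\qquad S'(\Omega(b))=h(\omega^+,\Omega)=p_+ .
\]
On the other hand, $\partial\Sigma$ is a band sum of two parallel copies of $a$, and also of two parallel copies of $b$.
Two handle slides over the curve colored by $\Omega$ therefore turn the binding into a split unknot.
Since $a$ and $b$ are unknots with framings $\pm1$ and $\mp1$, the scalars $S(\Omega(a))$ and $S(\Omega(b))$ are $p_+$ and $p_-$ in some order.
Comparing the products of the two values, we get $S=\pm S'$.

Finally, $S(1)=\langle4_1\rangle_{N,r}$.
Evaluating the ring on the highest weight vector $v_\lambda$ gives $S'(1)=\sum_\mu\zeta^{\pm(\lambda+\rho,\mu)}\tr(\Phi|\cL_\mu)$.
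Here $\lambda+\rho=r\rho$ and $\mu\in Q$, so every coefficient is $1$.
\end{proof}

\section{A factorization of $\Phi$}

In this section, we deform $\cL$ and write the deformed operator as a product of $2D$ cyclic quantum dilogarithms.

\subsection{A unipotent deformation}
The map $\phi$ acts on $H^1(\Sigma;\R)$ with eigenvalues $(3\pm\sqrt5)/2$.
Let $\chi$ be an eigenvector. It is injective on $H_1(\Sigma;\Z)$.
With the matrix units $e_{ij}$, the representations
\begin{equation}\label{eq:family}
\gamma\longmapsto\exp\Bigl(\chi(\gamma)\sum_{i=1}^{N-1}\epsilon_i\,e_{i+1,i}\Bigr)
\end{equation}
form a closed subvariety $\C^{N-1}$ of $\Hom(\pi_1\Sigma,PGL_N)$.
It is stable under $\phi$ and under the diagonal torus.
Let $R$ be the corresponding quotient of $\cZ$.
It is a skew polynomial ring in the $\epsilon_i$, with $\wt\epsilon_i=r\alpha_i$ and $\phi(\epsilon_i)=\kappa\epsilon_i$, where $\kappa>0$ is one of the two eigenvalues.
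For $\gamma\in\Z^{N-1}$ we write $\epsilon^\gamma=\prod\epsilon_i^{\gamma_i}$ and $|\gamma|=\sum\gamma_i$.

\begin{lemma}\label{lem:V}
There is a $Q$-graded $\cD$-module $\cV$, with a weight-preserving linear automorphism that we again call $\Phi$, such that the following hold.
\begin{enumerate}
\item The algebra $\cZ$ acts through $R$, the $\epsilon_i$ are invertible, and $\Phi d=\phi(d)\Phi$.
\item There is a decreasing filtration by $\Phi$-stable submodules $\cV^d$, $d\in\Z$, which is finite in each weight. It satisfies
\[
\epsilon_i\cV^d=\cV^{d+1},\qquad \cV^d/\cV^{d+1}=\bigoplus_{|\gamma|=d}\epsilon^\gamma\cL,\qquad \Phi(\epsilon^\gamma x)=\kappa^{|\gamma|}\epsilon^\gamma\Phi x.
\]
\item The boundary loop defines an action of $\fu^+$ and of the $\ell_\lambda$ that commutes with $\Phi$.
We have $\ell_\lambda=\zeta^{(\lambda,\mu)}$ on $\cV_\mu$, and $x_{\rm top}\cV\ne0$.
\end{enumerate}
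\end{lemma}

\begin{proof}
The algebra $\cD_R=R\otimes_\cZ\cD$ is graded free of finite rank over $R$, and $\cD_R/(\epsilon)=\End_\C(\cL)$.
Its weight zero part is finite-dimensional and meets $(\epsilon)$ in a nilpotent ideal.
So a rank one idempotent of weight zero lifts to $\cD_R$, and the lift generates a graded projective cover $\mathcal P$ of $\cL$.
The module $\mathcal P$ is free over $R$, with $\mathcal P/(\epsilon)\mathcal P=\cL$.
By Lemma \ref{lem:omega} and the uniqueness of projective covers, $\Phi$ lifts to a $\phi$-semilinear automorphism of $\mathcal P$.
Then $\cV=\mathcal P[\epsilon_1^{-1},\dots,\epsilon_{N-1}^{-1}]$ and $\cV^d=\sum_{|\gamma|=d}\epsilon^\gamma\mathcal P$ satisfy (1) and (2).

The representations \eqref{eq:family} are trivial on the boundary loop $\partial$.
Hence $f\mapsto f(\partial)$ induces an algebra map $\cL\to\cD_R$, whose image is fixed by $\phi$.
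In the solid torus, $\partial$ simply encircles the legs.
For a suitable orientation of $\partial$, the element $f(\partial)$ thus acts on the module $\cL$ through the Drinfeld map.
Now (3) follows from (2), from \eqref{eq:top}, and from the finite order of $\ell_\lambda$.
\end{proof}

We put $\cH=\{v\in\cV\mid\fu^+_{>0}v=0\}$.

\subsection{Ptolemy operators}
The following operators quantize the coordinates of Fock and Goncharov \cite{FG}, as in \cite{JLSS,LY}.
Regard the boundary of $\Sigma$ as a puncture.
Take an ideal quadrilateral, with its corners numbered counterclockwise.
Let $\bi=(i_1,\dots,i_4)$ satisfy $0\le i_s<N$ and $\sum i_s=N$.
Put the wedge product
\[
W_{\varpi_{i_1}}\otimes\dots\otimes W_{\varpi_{i_4}}\to\C
\]
as a coupon in the quadrilateral.
Lead its legs to the corners and then along the boundary to the marked point, and give them the highest weight states.
This defines an element $A_\bi\in\cD$ of weight $\sum\varpi_{i_s}$.

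An ideal triangulation gives $N^2-1$ such elements $A_v$.
They are those with $i_2i_4=0$, where the diagonal joins the corners $1$ and $3$, and where we count identified sides only once.

\begin{lemma}\label{lem:A}
The following hold.
\begin{enumerate}
\item On $\cV$, $A_\bi$ commutes with homogeneous elements of $\fu^+$ up to powers of $q$.
On $\cH$, another choice of legs multiplies it by a factor $\pm q^c\ell_\lambda$.
\item On $\cV$ we have $A_\bi^{Nr}=c_\bi\epsilon^\gamma$ for some $\gamma$, where $|c_\bi|$ is nonzero and independent of $r$.
\item On $\cH$, the $A_v$ commute up to powers of $q$.
A flip is a sequence of $D$ exchanges. Each replaces one operator $A_k$ of the current family by
\begin{equation}\label{eq:exchange}
A_k'=\tilde A(1-Y).
\end{equation}
Here $A_k\tilde A$ and $Y$ are Laurent monomials in the other members and the $\ell_\lambda$, with coefficients $\pm q^c$.
The operator $Y$ has weight zero, commutes with the other members, and satisfies $Y\tilde A=\zeta\tilde AY$.
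\end{enumerate}
All signs and exponents in (1) and (3) are independent of $r$.
\end{lemma}

\begin{proof}
(1) Let $\mathbf M\in\End(W\otimes\cV)$ be the matrix of the boundary loop colored by $W$.
Let $d\colon X\otimes\cV\to\cV$ be the action of a graph with legs $X$.
Sliding the loop past the graph gives
\[
\mathbf M\,(1\otimes d)=(1\otimes d)\,c_{X,W}\,\mathbf M\,c_{W,X}.
\]
Apply this to $v_\lambda\otimes x\otimes v$ with $x$ a highest weight vector.
Both braidings act by powers of $q$, and the first claim follows.

Two choices of legs differ by a framed braid in the collar of the boundary.
Such braids act through braidings, twists and $\mathbf M^{\pm1}$.
The first two give scalars on highest weight states, and $\mathbf M(v_\lambda\otimes v)=v_\lambda\otimes\ell_\lambda v$ for $v\in\cH$.

(2) Put $m=Nr$.
Pulling the maps $W_{m\varpi}\to W_\varpi^{\otimes m}$ along the legs, we write $A_\bi^m$ with a single coupon $\bigotimes_sW_{m\varpi_{i_s}}\to\C$.
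Tensor products of Weyl modules have Weyl filtrations, so the space of such morphisms has the classical dimension.
This dimension is one, because $GL_N$ has a dense orbit on the product of the four Grassmannians.

A second morphism is obtained from the quotient maps $W_{m\varpi}\to\Fr(V_{N\varpi})$ and the $N$-th power of the classical determinant.
On the tensor product of the extremal vectors given by a partition of $\{1,\dots,N\}$, both morphisms take values of modulus one.
So, up to a factor of modulus one, $A_\bi^m\in\cZ$ is the $N$-th power of the determinant formed by the first $i_s$ vectors of the flags at the four corners.

For \eqref{eq:family} with all $\epsilon_i\ne0$, these are osculating flags of a rational normal curve.
The four points of the curve are distinct, because $\chi$ is injective.
Hence the determinant is nonzero. It is a monomial in the $\epsilon_i$ by homogeneity.

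(3) By (1), we may lead the legs of all the $A_\bi$ of the quadrilateral along four fixed disjoint paths.
Then they multiply as elements of the braided tensor product of four copies of $\bigoplus_\lambda W_\lambda^*$, up to powers of $q$ that are bilinear in the weights at the corners.
The algebra of quantum $N\times4N$ matrices is the braided tensor product of its four square blocks.
In each block, the minors on the initial columns give $\bigoplus_\lambda W_\lambda^*$ \cite{TT}.
Thus, up to a twist of the same kind, $A_\bi$ corresponds to the minor that uses the first $i_s$ columns of the block $s$.

The minors for $\bi$ and $\bi'$ are weakly separated unless the signs of $\bi-\bi'$ alternate strictly.
This does not happen when $i_2i_4=i_2'i_4'=0$.
There are $D$ vectors $\bt\in\Z_{\geq0}^4$ with sum $N-2$.
In order of increasing $t_2+t_4$, we replace $\bt+e_1+e_3$ by $\bt+e_2+e_4$.
At the end we have the family of the flipped triangulation.

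Lemma \ref{lem:minors} applies at each step. It gives \eqref{eq:exchange}, where $-Y$ is a ratio of the two terms on the right of the three-term relation.
This ratio has weight zero at every corner, so the twist does not affect its commutation rules.
Any other member of the family commutes up to powers of $q$ with all three terms, and hence with the same power for each. So it commutes with $Y$.

By Lemma \ref{lem:minors}, the ratio commutes with the two diagonals up to $q^{2}$ and $q^{-2}$, respectively.
Shifting the numbering of the corners by one swaps the diagonals and inverts the ratio.
So one and the same choice of numerator, relative to the old diagonal and the orientation, gives $Y\tilde A=\zeta\tilde AY$ in all exchanges.
\end{proof}

We now fix a triangulation that two flips carry to its image under $\phi$.
The two layered tetrahedra are the regular ideal tetrahedra of $S^3\setminus4_1$ \cite{FH,Th}.
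After $2D$ exchanges we reach the operators $\phi(A_v)$, up to order and factors $\pm q^c\ell_\lambda$.
The four flips of $\phi^2$ remove all three edges, so every $A_v$ is replaced during the first $4D$ exchanges.

Let $\Gamma=\Z^{N^2-1}\oplus P$ be the lattice of exponents $m=((m_v),\lambda)$ of monomials in the $A_v$ and $\ell_\lambda$.
Such monomials commute up to $\zeta^{\{m,m'\}}$, for a rational skew form independent of $r$.
Identifying the exponents of $A_k'$ and $\tilde A$, we use the same lattice for all the later families.
Let $\Gamma_0$ be the kernel of $\wt\colon\Gamma\to Q$.
Let $\Gamma_Y\subset\Gamma_0$ be spanned by the exponents $y_1,\dots,y_{4D}$ of the first $4D$ operators $Y$.

\begin{proposition}\label{prop:free}
The following hold.
\begin{enumerate}
\item We have $P\subset\Gamma_Y=\{x\in\Gamma_0\mid\{x,\Gamma\}\subset\Z\}$ and $\Gamma_0/\Gamma_Y\cong H_1(\Sigma;\Z/N)$.
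\item The lattice $\Gamma_0/P$ has a basis $u_j,u_j'$ $(1\le j\le n)$ whose only nonzero pairings are $\{u_j,u_j'\}=1/d_j$, with positive integers $d_j$.
The elements $d_ju_j,d_ju_j'$ span $\Gamma_Y/P$.
\item Each $\cH_\mu$ is irreducible under the monomials of weight zero, of dimension $\prod_j rd_j=Nr^n$.
\item The module $\cV$ is free over $\fu^+$, and $\cH=x_{\rm top}\cV$.
\end{enumerate}
\end{proposition}

\begin{proof}
The weights $\varpi_i+\varpi_j+\varpi_k$ with $i+j+k=N$ generate $Q$, so $\wt$ is surjective.
At the exchange $t$, the form $\{y_t,\cdot\}$ is minus the current coordinate $m_k$.
The exchange negates $m_k$ and adds multiples of it to the other $m_v$.
Since every index is exchanged, the forms $\{y_t,\cdot\}$ span the same group as the initial coordinates $m_v$.

Together with $\{\lambda,m\}=(\lambda,\wt m)$ for $\lambda\in P$, this shows that the skew form is nondegenerate, and it gives the first assertion of (1).
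It also shows that the induced form on $\Gamma_0/P$ is nondegenerate, with dual lattice $\Gamma_Y/P$.
The rank is $N^2-N=2n$.
Now (2) is the normal form of a skew form, and $[\Gamma_0:\Gamma_Y]=\prod d_j^2$.

Counting a leg colored by $W_{\varpi_i}$ with multiplicity $i$, we get a homomorphism $\Gamma\to H_1(\Sigma;\Z/N)$ that kills $\Gamma_Y$.
Its restriction to $\Gamma_0$ is surjective, as one sees from the ratios of the three edges colored by $W_{\varpi_1}$.
Hence $\prod d_j\ge N$.

The space $\cH'=x_{\rm top}\cV\subset\cH$ is nonzero and stable under the $A_v^{\pm1}$.
So all $\cH'_\mu$ have the same dimension $h'>0$.
By (2), the monomials of weight zero act by $n$ pairs of clock and shift matrices of orders $rd_j$. Thus $h'$ is a multiple of $\prod rd_j$.
Preimages of a homogeneous basis of $\cH'$ generate a free $\fu^+$-submodule of $\cV$, whose weight spaces have dimension $r^nh'\ge Nr^{2n}$.
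By Lemma \ref{lem:V}, the average of $\dim\cV_\mu$ over $Q/rQ$ is $r^{1-N}\dim\cL=Nr^{2n}$.
So all these inequalities are equalities, and the remaining assertions follow.
\end{proof}

\subsection{The hyperbolic structure}
Let $\cM$ be the variety of representations $\pi_1\Sigma\to SL_N(\C)$ whose boundary holonomy lies in the upper triangular group $B$.
At $q=1$, the same graphs $A_\bi$ and $\ell_\lambda$ define functions on $\cM$.
They satisfy the identities of Lemma \ref{lem:A}\,(1),\,(3) with $q=1$, by the same proofs.
We put $z=e^{-\pi i/3}$, so that $|z|=|1-z|=1$.

\begin{lemma}\label{lem:geom}
There is a point $\varrho\in\cM$ with the following properties.
\begin{enumerate}
\item At $\varrho$, every $Y$ equals $z$, $\phi(A_v)=A_v$, and $|A_v|=|\ell_\lambda|=1$.
\item The logarithmic differentials at $\varrho$ embed $\Gamma_\C=\Gamma\otimes\C$ into the cotangent space.
On $\Gamma_\C$, the map $\phi$ induces a linear map $\mathsf M$ that preserves $\wt$ and fixes $P$ pointwise.
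\item Let $\dot p$ be a linear form on $\Gamma_\C$, and suppose that $\dot p(\mathsf Mm-m)=(\dot m,\wt m)$ for some $\dot m\in Q_\C$ and all $m$.
Then $\dot p(\lambda)=\tau(\dot m,\lambda)$ for $\lambda\in P$, where $\tau=\pm2\sqrt{-3}$ is a constant.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lift the hyperbolic holonomy to $SL_2(\C)$ so that the meridian is unipotent and upper triangular.
Compose it with the $N$-dimensional irreducible representation and restrict to the fiber.
Since $\phi$ acts as conjugation by the meridian, $\phi(A_v)=A_v$ at this point.

The flags at the corners of a quadrilateral osculate a rational normal curve at the vertices $p_1,\dots,p_4$ of the corresponding tetrahedron.
By the confluent Vandermonde formula, $A_\bi$ is $\prod_{s<t}(p_t-p_s)^{i_si_t}$ times nonzero factors that each depend on one corner and its index.
Hence
\[
Y^{\pm1}=-\frac{(p_4-p_1)(p_3-p_2)}{(p_2-p_1)(p_4-p_3)},
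\]
with the same sign in all exchanges.
The tetrahedra are regular and coherently oriented, so all $Y$ equal $z$ or all equal $\bar z$.
In the second case we take the complex conjugate representation.

Now all monomials with exponent in $\Gamma_Y$, and therefore in $\Gamma_0$, have modulus one.
Conjugating by a diagonal matrix, we obtain $|A_v|=1$.

(2) The representation $\varrho$ is irreducible, so $\cM$ is smooth at $\varrho$.
By \cite{FG}, the triple ratios and cross-ratios of the triangulation are local coordinates on $\cM/B$.
These $N^2-1$ functions are monomials of weight zero.
The diagonal torus gives the remaining $N-1$ directions.
The statements about $\mathsf M$ follow from \eqref{eq:exchange} and $\phi(\ell_\lambda)=\ell_\lambda$.

(3) By (2), $\dot p$ comes from a deformation $\varrho'$ over $\C[\varepsilon]/(\varepsilon^2)$.
By assumption, $\varrho'$ and its image under $\phi$ have the same coordinates of weight zero.
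So they are conjugate by an upper triangular deformation $g$ of the meridian, whose diagonal is $1\pm\varepsilon\dot m$.
It commutes with the longitude $l=\varrho'(\partial)$.

At $\varepsilon=0$, the matrix $\log g$ is regular nilpotent, and $\log(\pm l)=\pm2\sqrt{-3}\,\log g$ by the cusp shape of $4_1$ \cite{Th}.
Since $\log g$ has a cyclic vector, $\log(\pm l)$ is a polynomial in $\log g$ of degree less than $N$.
All its coefficients except the linear one are divisible by $\varepsilon$.
Taking diagonal parts, and using that both traces vanish, we get the claim.
\end{proof}

\subsection{Cyclic quantum dilogarithms}
By Lemma \ref{lem:A}\,(2), the monomials of weight zero in the operators $|c_v|^{-1/Nr}A_v$ generate a relatively compact group on $\cH_0$.
Choose an invariant inner product and transport it to the other $\cH_\mu$, which we take to be mutually orthogonal.
Then each $A_v$ is $1+O(1/r)$ times a unitary operator.

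From now on, a \emph{monomial} is an operator $c_r\ell_\lambda\prod A_v^{m_v}$ with $c_r=c+O(1/r)$ and $|c|=1$.
Its \emph{value} is that of the function $c\,\ell_\lambda\prod A_v^{m_v}$ at $\varrho$.

\begin{proposition}\label{prop:factor}
On $\cH$ we have
\[
\Phi=\Theta\,\psi_1(Y_1)\cdots\psi_{2D}(Y_{2D})\,U,
\]
where the factors have the following properties.
\begin{enumerate}
\item $Y_t$ is a monomial with exponent $y_t$ and value $z$.
\item $\psi_t$ is a function on the spectrum of $Y_t$ that equals $1$ at an eigenvalue nearest to $z$.
For some $\delta_t=1-z+O(1/r)$ and some $c,C>0$,
\[
\psi_t(\zeta y)=\delta_t^{-1}(1-y)\,\psi_t(y),\qquad|\psi_t(y)|\le Ce^{-cr|y-z|^2}.
\]
\item Conjugation by $U$ sends each monomial to a monomial with the same value.
It acts on $\Gamma_0/\Gamma_Y=H_1(\Sigma;\Z/N)$ as $\phi$.
\item On $\cH_\mu$, $U$ is a positive multiple of a unitary operator. The multiple is $\asymp1$ for $\mu=O(r)$.
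\end{enumerate}
\end{proposition}

\begin{proof}
Put $\Psi_t=\psi_1(Y_1)\cdots\psi_t(Y_t)$.
We show by induction that conjugation by $\Psi_t^{-1}$ turns each operator of the $t$-th family into a monomial, whose value is the value of the corresponding function at $\varrho$.

Suppose this holds for $t-1$. Then \eqref{eq:exchange} becomes $\tilde B(1-Y_t)$ with monomials $\tilde B$ and $Y_t$, and $Y_t$ has value $z$.
The operator $Y_t^r$ commutes with all monomials, so it is a scalar by Proposition \ref{prop:free}.
Since $A_k'^{\,r}=\tilde A^r(1-Y^r)$, Lemma \ref{lem:A}\,(2) shows that $|Y_t^r|$ and $|1-Y_t^r|$ are nonzero and independent of $r$.
Let $\delta_t$ be an $r$-th root of $1-Y_t^r$ nearest to $1-z$.
The recursion in (2) then defines $\psi_t$, and
\[
\psi_t(Y_t)\,(\delta_t\tilde B)\,\psi_t(Y_t)^{-1}=\tilde B(1-Y_t).
\]
The other members commute with $Y_t$. This completes the induction.
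Since $\Phi A_v\Phi^{-1}=\phi(A_v)$, the operator $U=\Theta^{-1}\Psi_{2D}^{-1}\Phi$ satisfies (3).

The eigenvalues $y=|y|e^{i\vartheta}$ of $Y_t$ satisfy $|y|=1+O(1/r)$ and $|1-y|\ge c/r$.
Comparing the recursion with an integral, we make an error $O(1/(r|1-y|))$ in each step. Hence
\[
\log|\psi_t(y)|=\frac r{2\pi}\Bigl(\int_0^\vartheta\log|1-e^{ix}|\,dx-v_3\Bigr)+O\bigl(1+\bigl|\log|1-y|\bigr|\bigr).
\]
The integral is periodic with mean zero. Its only maximum is the nondegenerate maximum $v_3$ at $e^{i\vartheta}=z$.
This gives the bound in (2). It also shows that the geometric mean of $|\psi_t|$ is $\asymp e^{-rv_3/2\pi}$.

By (3), $U^*U$ commutes with the monomials of weight zero, so it is a scalar on each $\cH_\mu$.
This scalar changes by a factor $1+O(1/r)$ when $\mu$ changes by $\wt A_v$.
For (4), it is therefore enough to compute a geometric mean.

Take a fundamental domain for $rQ$ within distance $O(r)$ of the origin.
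On the sum of the corresponding $\cV_\mu$, the moduli of the eigenvalues of $\Phi$ have geometric mean $\asymp1$, by Lemmas \ref{lem:omega} and \ref{lem:V}.
By freeness, these are the eigenvalues on the spaces $\cH_\mu$, where $\mu$ runs over $r^n$ translates of the domain.
Over each translate, the eigenvalues of $Y_t$ have equal multiplicities, as conjugation by $\tilde B$ and by the $\epsilon_i$ shows.
So $\Psi_{2D}$ contributes a factor $\asymp\Theta^{-1}$ to the geometric mean, and (4) follows.
\end{proof}

\section{Eigenvalues of $\Phi$}

In this section, we describe the large eigenvalues of $\Phi$ on $\cH$.
Choose $\mu_0\in Q$ with $\mu_0=O(r)$ and $\zeta^{(\lambda,\mu_0)}=\ell_\lambda(\varrho)+O(1/r)$ for each $\lambda$.
Let $\cQ\subset Q$ be the fundamental parallelepiped for $rQ$ centered at $\mu_0$. For $\mu\in\cQ$ we put
\[
T_\mu=\Theta^{-1}\Phi|_{\cH_\mu},\qquad s(\mu)=(\mu-\mu_0)/\sqrt r .
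\]
We also put $Y_{t+2D}=UY_tU^{-1}$, $\psi_{t+2D}=\psi_t$ and
\[
Z_t=\sqrt r\,(Y_t-z),\qquad H=1+\sum_{t=1}^{4D}Z_t^*Z_t .
\]

\subsection{A uniform bound}

\begin{lemma}\label{lem:bound}
For each word $w$ in the $Z_t$ and $Z_t^*$, the norm of $wT_\mu^2$ is bounded uniformly in $r$ and $\mu\in\cQ$.
For each $p$, the eigenvalues of $T_\mu$, ordered by decreasing modulus, satisfy
\[
|\lambda_k(T_\mu)|\le C_p\,k^{-p}(1+|s(\mu)|)^{-p}.
\]
\end{lemma}

\begin{proof}
Consider the operations $f\mapsto\sqrt r(y-z)f$ and $f\mapsto\sqrt r(f(\zeta y)-f(y))$.
Call a sequence of functions \emph{rapid} if it remains uniformly bounded after any fixed number of these operations.
The $\psi_t$ are rapid by Proposition \ref{prop:factor}\,(2).
With $k=\{y_t,y_j\}\in\Z$, we have
\[
Z_tf(Y_j)=f(\zeta^kY_j)Z_t+z\sqrt r\,\bigl(f(\zeta^kY_j)-f(Y_j)\bigr).
\]
So we can move $Z_t$ to the right until the $t$-th factor absorbs it.
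Hence the finite sums of products $f_1(Y_1)\cdots f_{4D}(Y_{4D})$ of rapid functions are closed under left multiplication by the $Z_t$.
Moreover $Z_t^*=-z^{-1}Y_t^{-1}(Z_t+O(r^{-1/2}))$, and $Y_t^{-1}$ can be moved to the left of a word.
Since $T_\mu^2=\psi_1(Y_1)\cdots\psi_{4D}(Y_{4D})U^2$, the first claim follows.

Let $M$ be a fixed unitary monomial of value $1$ with exponent in $\Gamma_Y$.
By the triangle inequality, $H\ge c\,r(M-1)^*(M-1)$.
The exponents $\varpi_i$ give $H\ge c(1+|s(\mu)|^2)$ on $\cH_\mu$.

Next we use the exponents $d_ju_j$ and $d_ju_j'$, in the model $\cH_\mu=\ell^2(\prod\Z/rd_j)$.
They show that a unit vector $v$ with $\langle Hv,v\rangle\le E$ has at least $99\%$ of its mass on a fixed set of $O((Er)^{n/2})$ positions, and likewise on a fixed set of as many frequencies.
The product of the two projections has squared Hilbert--Schmidt norm $O(E^n)$.
Hence $H$ has $O(E^n)$ eigenvalues below $E$ on $\cH_\mu$.

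As $H^pT_\mu^2$ is bounded for every $p$, the singular values of $T_\mu^2$ satisfy bounds of the stated form.
By Weyl's inequality, $|\lambda_k(T_\mu)|^{2k}$ is at most the product of the first $k$ of them.
\end{proof}

\subsection{The limit operator}
For $m\in\Gamma$, let $M_m$ be a unitary monomial with exponent $m$ and value $1$.
We choose the model $\cH_{\mu_0}=\ell^2(\prod\Z/rd_j)$ so that the monomials for $u_j,u_j'$ are the clock and shift matrices times $1+O(1/r)$.

A test function $f\in C_c^\infty(\R^n)$ gives the vector $k\mapsto r^{-n/4}f(k/\sqrt r)$.
Translating this vector in position and frequency, we get for each character $\xi$ of $\Gamma_0/\Gamma_Y$ a vector on which $M_m$ tends to $\xi(m)$ for $m\in\Gamma_0$.
This defines asymptotically isometric maps $\iota_r$ on the test functions of
\[
\cK=\bigoplus_\xi\cK_\xi,\qquad\cK_\xi=L^2(\R^n).
\]
We write $v_r\to v$ if $\limsup\|v_r-\iota_rf\|\le\|v-f\|$ for all test functions $f$.
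Uniformly bounded operators $T_r$ \emph{converge} to $T$ if $v_r\to v$ implies $T_rv_r\to Tv$.

Fix unitary monomials $X_i$ of weight $\alpha_i$ and value $1$.
For $\nu=\sum\nu_i\alpha_i$, we identify $\cH_{\mu_0}$ with $\cH_{\mu_0+\nu}$ by $X^\nu=\prod X_i^{\nu_i}$.
Along a sequence $\mu_r$ with $s(\mu_r)\to s$, the formulas for the clock and shift matrices give two facts.
\begin{enumerate}
\item[(a)] For $m\in\Gamma_0$ and $k/\sqrt r\to t$, we have $(\xi(m)^{-1}M_m)^k\to e^{it\hat m}$ on $\cK_\xi$.
Here $\hat m$ is a real linear combination of the $x_j$, the $i\partial/\partial x_j$ and the coordinates of $s$.
Hence bounded continuous functions of $Z_t$ converge to the same functions of $iz\hat y_t$.
In particular, $Z_tv_r\to iz\hat y_tv$ if $v_r\to v$ and $Z_t^2v_r$ is bounded.
\item[(b)] If $\langle Hv_r,v_r\rangle$ is bounded, then $v_r$ has a convergent subsequence.
This is the Kolmogorov--Riesz criterion.
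\end{enumerate}
In the same way, for any $m\in\Gamma$, the operator $\sqrt r(M_m-1)$ tends to an operator $i\hat m$ on test functions of $(s,x)$ in the summand $\xi=1$.
We have
\[
[\hat m,\hat m']=-2\pi i\{m,m'\},\qquad\hat\lambda=2\pi(\lambda,s)\quad(\lambda\in P),
\]
and the part of $\hat m$ that differentiates in $s$ is $i\partial_{\wt m}$.

By (b) and Proposition \ref{prop:factor}, every sequence of integers $r$ has a subsequence along which $U|_{\cH_{\mu_0}}$ and its inverse converge.
\emph{In the rest of this section, $r$ runs through such a subsequence.}

\begin{lemma}\label{lem:limit}
Let $s(\mu_r)\to s$, and let $\mu_r-\mu_0$ be constant modulo $NQ$.
Then $T_{\mu_r}$ converges to an injective operator $G_s$ with the following properties.
\begin{enumerate}
\item $G_s$ permutes the summands $\cK_\xi$ and preserves only $\cK_1$.
Its restriction to $\cK_1$ depends only on $s$, and does so smoothly.
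\item $G\hat m=\widehat{\mathsf Mm}\,G$ for $m\in\Gamma_0$. On the summand $\xi=1$, this holds for all $m\in\Gamma$.
\item $G_s^2$ and its adjoint map $\cK$ into the Schwartz space.
\item The nonzero eigenvalues converge with their multiplicities, and so do the spectral projections.
\end{enumerate}
\end{lemma}

\begin{proof}
Solving the recursion for $\psi_t$ near $z$ and using (a), we find
\[
\psi_t(Y_t)\longrightarrow\exp\bigl(-iz^2\hat y_t^{\,2}/4\pi\bigr).
\]
We have $UX_iU^{-1}=(1+O(1/r))X_iM_{m_i}$ with $m_i\in\Gamma_0$.
So for $\nu=O(\sqrt r)$,
\[
X^{-\nu}UX^\nu=(1+o(1))\,\zeta^{b(\nu)}\prod_iM_{m_i}^{\nu_i}\;U,
\]
with a fixed quadratic form $b$. By (a), this converges.
The characters $\xi$ are permuted according to $\phi$.
Only $\xi=1$ is fixed, because $\det(\phi-1)=-1$ on $H_1(\Sigma)$. This proves (1).

The limit of $U$ acts on the $\hat m$ as $U$ acts on exponents.
The $t$-th Gaussian sends $\hat m$ to $\hat m-\frac z{1-z}\{y_t,m\}\hat y_t$, which is the logarithmic derivative of \eqref{eq:exchange} at $Y=z$. This proves (2).

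The $\hat y_t$ span all position and momentum operators, modulo constants.
So (3) follows from Lemma \ref{lem:bound} and from the same estimate with the word on the right.

In particular $G_s^2$ is compact.
Suppose that $\lambda\ne0$ is not an eigenvalue of $G_s$, and write $T_r=T_{\mu_r}$.
If $(\lambda-T_r)v_r\to0$ for unit vectors $v_r$, then $v_r-\lambda^{-2}T_r^2v_r\to0$.
By (b), a subsequence would converge to an eigenvector.
So the resolvents are bounded, and hence they converge. So do the spectral projections.
A bounded sequence in the ranges of these projections is $T_r^2$ applied to a bounded sequence, so it has a convergent subsequence.
Therefore the ranks agree for large $r$. This proves (4).
\end{proof}

The following argument is standard for the oscillator semigroup \cite{Ho}.

\begin{proposition}\label{prop:spectrum}
The generalized eigenvectors of $G_s$ with nonzero eigenvalue span $\bigoplus_\xi\C[x]f_s$, where $f_s$ is a Gaussian.
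For $\eta>0$, those with eigenvalue of modulus at least $\eta$ have polynomial degree bounded independently of $s$.
There is a constant $c_0\ne0$ such that, uniformly for bounded $s=s(\mu)$,
\[
\tr T_\mu=c_0\exp\Bigl(-\frac{\pi(s,s)}{2\sqrt3}\Bigr)+o(1).
\]
\end{proposition}

\begin{proof}
Take an even power $G_s^k$ that preserves every $\cK_\xi$.
By Lemma \ref{lem:limit}\,(2),\,(3), its kernel on $\cK_\xi$ is a nonzero Schwartz function on $\R^{2n}$ annihilated by $2n$ independent operators that are affine in positions and momenta.
So the kernel is a Gaussian, and the trace is nonzero.
By Lidskii's theorem, the span $\cE\subset\cK_\xi$ of the generalized eigenvectors with nonzero eigenvalue is not zero.

Let $m\in\Gamma_0\otimes\C$ be a generalized eigenvector of $\mathsf M$ with eigenvalue $\sigma$.
Then $\hat m$ maps the generalized eigenspace of $G_s^k$ for $\lambda$ to that for $\sigma^k\lambda$.
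Let $\cE^{\rm top}$ be the finite-dimensional part of $\cE$ where $|\lambda|$ is maximal.
If the symplectic map $\mathsf M$ had an eigenvalue of modulus one on $(\Gamma_0/P)\otimes\C$, two operators with commutator $1$ would act on $\cE^{\rm top}$. This is impossible. Hence
\[
\Gamma_\C=E^+\oplus E^-\oplus E^0 .
\]
Here $E^\pm\subset\Gamma_0\otimes\C$ are the expanding and contracting subspaces, isotropic of dimension $n$.
The generalized $1$-eigenspace $E^0$ is orthogonal to them, and it is an extension of $Q_\C$ by $P_\C$.

The operators from $E^+$ annihilate $\cE^{\rm top}$, so this space is spanned by a Gaussian $f_s$.
They act locally nilpotently on $\cE$, so $\cE=\operatorname{Sym}(E^-)f_s=\C[x]f_s$.
Let $\sigma_1,\dots,\sigma_n$ be the eigenvalues of $\mathsf M$ on $E^-$.
In degree $d$, the eigenvalues of $G_s$ have modulus $O(\max|\sigma_j|^d)$. This gives the first two claims.

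The eigenvalues on a nontrivial cycle of summands add up to zero.
On $\cK_1$ we have $G_sf_s=\lambda_0(s)f_s$, and the eigenvalues add up to
\[
\lambda_0(s)\prod_j(1-\sigma_j)^{-1}\ne0 .
\]
By Lemmas \ref{lem:bound} and \ref{lem:limit}, this is the limit of $\tr T_{\mu_r}$ whenever $s(\mu_r)\to s$.

It remains to find $\lambda_0(s)$.
Let $w\in E^0$ have weight $\nu\in Q$. Then $\mathsf Mw-w\in P_\C$.
Every form $\dot p$ that vanishes on $E^\pm$ satisfies the hypothesis of Lemma \ref{lem:geom}\,(3).
So $\dot p(\mathsf Mw-w)=(\dot m,\nu)=\tau^{-1}\dot p(\nu)$, and we get $\mathsf Mw=w+\tau^{-1}\nu$, with $\nu$ regarded as an element of $P$.

Choose $f_s$ smooth in $s$.
Since $\hat w$ commutes with $E^+$, it multiplies $f_s(x)$ by a function of $s$.
Applying $G\hat w=\widehat{\mathsf Mw}\,G$ to $f_s(x)$, we obtain
\[
i\,\partial_\nu\lambda_0+2\pi\tau^{-1}(\nu,s)\lambda_0=0 .
\]
Thus $\lambda_0(s)=\lambda_0(0)\exp(\pm\pi(s,s)/2\sqrt3)$.
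The sign is negative by Lemma \ref{lem:bound}.
\end{proof}

\subsection{Invariant subspaces}
Let $E_\mu(\eta)$ be the sum of the generalized eigenspaces of $T_\mu$ for the eigenvalues of modulus greater than $\eta$.
We call a graded subspace $F\subset\cH$ \emph{stable} if it is preserved by $\Phi$ and by the $A_v$.
It need not be preserved by the $A_v^{-1}$.

\begin{lemma}\label{lem:stable}
Let $\eta>0$. For large $r$ and every stable $F$, the intersection $F_\mu\cap E_\mu(\eta)$ is either $0$ or $E_\mu(\eta)$, except for at most $C_\eta r^{(N-2)/2}$ weights $\mu\in\cQ$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bound}, $E_\mu(\eta)=0$ outside a ball $|s(\mu)|\le L$.
By Proposition \ref{prop:spectrum}, there is $\eta'<\eta$ with $E_\mu(\eta')\ne0$ throughout this ball.
We claim that there is a nonzero $\nu\in Q$ such that, for large $r$, all stable $F$ and all $\mu$ in the ball,
\begin{equation}\label{eq:step}
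F_\mu\cap E_\mu(\eta')\ne0\quad\Longrightarrow\quad F_{\mu+\nu}\supset E_{\mu+\nu}(\eta').
\end{equation}
Then each line $\mu+\Z\nu$ contains at most one exceptional weight, and the lemma follows.

Let $d$ be the degree bound of Proposition \ref{prop:spectrum} for $\eta'/2$, and put $\cE_d=\bigoplus_\xi\C[x]_{\le d}f_s$.
Let $\mathcal B$ be the span of the products of a projection onto some $\cK_\xi$ with a word of length at most $2d$ in the $\hat y_t$.
Then $\mathcal Bv\supset\cE_d$ for every nonzero $v\in\cE_d$.

The projections are limits of fixed linear combinations of monomials of weight zero, and $iz\hat y_t$ is the limit of $Z_t$.
So the elements of $\mathcal B$ are limits of Laurent polynomials $b_r$ whose exponents lie in a fixed finite set.
Choose $k\geq1$ so that $A^*=\prod_vA_v^k$ clears all negative powers of the $A_v$ in this set, and let $\nu=\wt A^*$.
Since the $\ell_\lambda$ are scalars on weight spaces, $A^*b_rF_\mu\subset F_{\mu+\nu}$.

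Suppose that \eqref{eq:step} fails along a sequence, and take unit vectors $v_r\in F_{\mu_r}\cap E_{\mu_r}(\eta')$.
After passing to a subsequence, Lemma \ref{lem:limit} applies to $\mu_r$ and to $\mu_r+\nu$, and $v_r$ converges to a nonzero $v\in\cE_d$.
The sequence $v_r$ is $T_{\mu_r}^2$ applied to a bounded sequence, so all words in the $Z_t$ are bounded on it.
By (a), the vectors $b_rv_r$ converge to the corresponding elements of $\mathcal Bv$.
The limit of $A^*$ is a nonzero scalar on each $\cK_\xi$.
Thus every vector of $\cE_d$ is a limit of vectors of $F_{\mu_r+\nu}$.

Choose $\eta''\in(\eta'/2,\eta')$ that is not the modulus of a limit eigenvalue.
The spectral projection onto $E_{\mu_r+\nu}(\eta'')$ preserves $F$.
Applying it and using Lemma \ref{lem:limit}\,(4), we find that $F$ contains a basis of this space for large $r$.
This is a contradiction.
\end{proof}

\section{Calculation of the growth rate}

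We first rewrite the trace on $\cL$ in terms of $\cH$. By Lemma \ref{lem:V}\,(2),
\[
\tr(\Phi\,|\,\cL)=\sum_{\mu\in Q/rQ}\ \sum_d\kappa^{-d}\tr\bigl(\Phi\,\big|\,\cV^d_\mu/\cV^{d+1}_\mu\bigr).
\]
Let $x_1,\dots,x_{r^n}$ be a homogeneous basis of $\fu^+$, ordered by increasing height, and put $\cV_{(j)}=\sum_{i\ge j}x_i\cV$.
By freeness, $x_jv\mapsto x_{\rm top}v$ is an isomorphism $\cV_{(j)}/\cV_{(j+1)}\to\cH$.
It shifts weights by $O(r)$, commutes with $\Phi$, and commutes with the $A_v$ and $\epsilon_i$ up to scalars.

So the filtration $\cV^d$ induces, for each $j$, a filtration of $\cH$ by stable subspaces $F_j^d$ with $\epsilon_iF_j^d=F_j^{d+1}$.
This periodicity allows us to take the weights in $\cQ$. With Proposition \ref{prop:trace}, we get
\begin{equation}\label{eq:sum}
\langle4_1\rangle_{N,r}=\pm\,\Theta\sum_{j=1}^{r^n}S_j,\qquad
S_j=\sum_{\mu\in\cQ}\sum_d\kappa^{-d}\tr\bigl(T_\mu\,\big|\,F^d_{j,\mu}/F^{d+1}_{j,\mu}\bigr).
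\end{equation}
Since the weights of $\cL$ are $O(r)$, only a bounded range of $d$ occurs.

\begin{theorem}\label{thm:main}
For every $N\ge2$ there are constants $0<c<C$ such that, for all sufficiently large $r$,
\[
c\ \le\ |\langle4_1\rangle_{N,r}|\;r^{-(N^2-1)/2}\exp\Bigl(-\frac r{2\pi}\,\frac{N^3-N}6\,\Vol(S^3\setminus4_1)\Bigr)\ \le\ C.
\]
\end{theorem}

\begin{proof}
Since $n+(N-1)/2=(N^2-1)/2$, we have to show that $|\sum_jS_j|\asymp r^n\,r^{(N-1)/2}$.
Lemma \ref{lem:bound} gives $S_j=O(r^{(N-1)/2})$, which is the upper bound.

If the lower bound fails, the ratio tends to zero along some sequence of $r$.
We pass to a subsequence as in Section 5. This fixes $c_0\neq0$.

Let $\eta>0$.
By Lemma \ref{lem:bound}, the eigenvalues of modulus at most $\eta$ contribute at most $\varepsilon(\eta)r^{(N-1)/2}$ in absolute value to $S_j$, where $\varepsilon(\eta)\to0$ as $\eta\to0$.
By Lemma \ref{lem:stable}, for all but $O_\eta(r^{(N-2)/2})$ weights $\mu$, all the other eigenvalues of $T_\mu$ occur in a single step $d(j,\mu)$ of the filtration.
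We put $d(j,\mu)=0$ if $\mu$ is exceptional or if there are no such eigenvalues.
Using Proposition \ref{prop:spectrum}, and Lemma \ref{lem:bound} for large $s(\mu)$, we obtain
\[
S_j=c_0\sum_{\mu\in\cQ}\kappa^{-d(j,\mu)}\exp\Bigl(-\frac{\pi|s(\mu)|^2}{2\sqrt3}\Bigr)+\bigl(O(\varepsilon(\eta))+o(1)\bigr)\,r^{(N-1)/2},
\]
uniformly in $j$.

All terms of the sum are positive, and the $d(j,\mu)$ are bounded.
So the sum is at least $c'r^{(N-1)/2}$, with $c'>0$ independent of $j$ and $\eta$.
For small $\eta$ and large $r$, it follows that $\operatorname{Re}(S_j/c_0)\ge\frac12c'r^{(N-1)/2}$ for all $j$.
By \eqref{eq:sum}, this contradicts the choice of the sequence.
\end{proof}

\begin{corollary}
The figure-eight knot satisfies \eqref{eq:VC} for every $N\ge2$:
\[
\lim_{r\to\infty}\frac{2\pi}r\log|\langle4_1\rangle_{N,r}|=\frac{N^3-N}6\,\Vol(S^3\setminus4_1).
\]
\end{corollary}

\end{document}
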